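\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{observation}[definition]{Observation}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{definition}
\newtheorem{algo}[definition]{Algorithm}

\newcommand{\eps}{\varepsilon}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ed}{\mathsf{ed}}
\newcommand{\ham}{\mathsf{Ham}}
\newcommand{\Sel}{\mathsf{Sel}}
\newcommand{\Est}{\mathsf{Est}}
\newcommand{\lab}{\mathsf{lab}}

\title{Approximating Edit Distance from Short Sketches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how many bits of a word must be kept in order to approximate its edit distance to another word within a factor $1\pm\eps$.

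For the Hamming and $L_p$ distances, $p\le 2$, polylogarithmically many bits suffice, and such sketches drive the streaming algorithms for approximate pattern matching. Nothing comparable was available for the edit distance. For words of length $n$ at distance at most $k$, the best bound was the $k\cdot n^{o(1)}$ bits of the exact sketch of [STOC'24, Kouck\'y and Saks], which gives no compression when a constant fraction of the letters is noisy.

We show that, for every constant $\eps>0$, sketches of $\sqrt{k}\cdot n^{o(1)}$ bits give a $(1\pm\eps)$-approximation. In particular, $n^{1/2+o(1)}$ bits suffice for all distances. If only the pattern is compressed, then $n^{o(1)}$ bits suffice to approximate its edit distance to every subword of a text. As a tool, we show that the edit distance embeds into the Hamming distance with expected distortion $2^{\Oh(\sqrt{\log n\log\log n})}$ by a map that does nothing but insert blanks.
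\end{abstract}

\section{Introduction}
Approximate pattern matching asks how far a pattern $P$ is from each subword of a text $T$. When the words are too long to be stored, or are held in different places, the distances must be computed from short summaries. For distances that compare two words position by position, a small relative error makes the summaries exponentially shorter. We study the same question for noise that also inserts and deletes letters.

\begin{definition}[Hamming and edit distances]
The Hamming distance $\ham(x,y)$ of two words of equal length is the number of positions at which they differ. The edit distance $\ed(x,y)$ of two words is the least number of insertions, deletions and substitutions of letters that turn $x$ into $y$.
\end{definition}

\begin{definition}[Sketches]
A sketch is a map from words to bit strings that may depend on public randomness. The decoder of a \emph{two-sided} sketch receives the sketches of $x$ and $y$. The decoder of a \emph{one-sided} sketch receives the sketch of $x$ and the word $y$ itself.
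\end{definition}

A one-sided sketch is the same as a one-way communication protocol. Throughout, words have length at most $n$, the alphabet has size $n^{\Oh(1)}$, and logarithms are binary. ``With high probability'' (w.h.p.) means with probability $1-n^{-c}$ for a constant $c$ of our choice.

\subparagraph*{Hamming and $L_p$ distances.}
Clifford and Starikovskaya~\cite{CS} approximated the Hamming distances between a pattern of length $n$ and a streaming text in $\widetilde\Oh(\eps^{-5}\sqrt n)$ space. Starikovskaya, Svagerka and Uzna\'nski~\cite{SSU} reduced this to $\widetilde\Oh(\eps^{-2}\sqrt n)$ and obtained the same dependence on $n$ for all $L_p$ distances with $p\le2$. Their motivation was data with a constant rate of noise, where algorithms for small distances do not help. Chan et al.~\cite{CGKKP} achieved $\widetilde\Oh(\eps^{-2}\sqrt k)$ space for Hamming distances up to $k$, and Uzna\'nski~\cite{Uzn} recently achieved $\eps^{-8/5}n^{2/5+o(1)}$ for a preprocessed pattern. All of these algorithms use the fact that, once the shift is fixed, it is known which letters face each other.

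\subparagraph*{Edit distance in the offline setting.}
Andoni, Krauthgamer and Onak~\cite{AKO} computed a polylogarithmic approximation by sampling a tree of subwords, and Andoni and Nosatzki~\cite{AN} a constant-factor approximation, both in time close to linear. Mao and Rubinstein~\cite{MR} gave a $(1+\eps)$-approximation in slightly subquadratic time, and a recent preprint~\cite{OAI1} gives one in $n^{1+o(1)}$ time. These algorithms have access to both words.

\subparagraph*{Sketching the edit distance.}
A line of work~\cite{BZ,JNW,KPS,BK} on computing distances up to $k$ exactly led to the two-sided sketch of Kouck\'y and Saks~\cite{KS}, of size $k\cdot 2^{\Oh(\sqrt{\log n\log\log n})}$. Exact sketches need $\Omega(k)$ bits~\cite{JNW}. One-sided exact sketches of $\Oh(k\log n)$ bits are classical~\cite{Orl}. At the other extreme, the embedding of Ostrovsky and Rabani~\cite{OR} yields very short sketches with approximation factor $2^{\Oh(\sqrt{\log n\log\log n})}$. Kouck\'y and Saks point out that no counterpart of the approximate Hamming sketches is known. We know of no published $(1\pm\eps)$-approximate sketch of size $k^{1-\Omega(1)}n^{o(1)}$, even a one-sided one.

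\subsection{Our results}

\begin{theorem}\label{th:main}
For every constant $\eps>0$, the following sketches exist and are correct w.h.p.
\begin{enumerate}
\item For every $1\le k\le n$, a two-sided sketch of $\sqrt k\cdot n^{o(1)}$ bits that gives a $(1\pm\eps)$-approximation of $\min(\ed(x,y),k)$. For $k=n$, it has $n^{1/2+o(1)}$ bits and handles all distances.
\item A one-sided sketch of $n^{o(1)}$ bits that gives a $(1\pm\eps)$-approximation of $\ed(x,y)$.
\end{enumerate}
\end{theorem}

The error is multiplicative at every distance, and nothing is assumed about periodicity. A union bound over the subwords of a text gives the following.

\begin{corollary}
A pattern can be compressed to $n^{o(1)}$ bits so that, given any text of length at most $n$, one can w.h.p.\ $(1\pm\eps)$-approximate the edit distance between the pattern and every subword of the text.
\end{corollary}

The proof starts from an embedding that aligns all words with each other at once. A \emph{padding} of $x$ is a word obtained from $x$ by inserting blanks. If $X,Y$ are paddings of $x,y$ of equal length, then $\ed(x,y)\le\ham(X,Y)$.

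\begin{theorem}\label{th:pad}
There is a random map $\varphi$ that sends each word of length at most $n$ to one of its paddings, all of the same length $n^{1+o(1)}$, such that for all $x,y$,
\[\Ex[\ham(\varphi(x),\varphi(y))]\le D\cdot\ed(x,y),\qquad D=2^{\Oh(\sqrt{\log n\log\log n})}.\]
\end{theorem}

The embedding of~\cite{OR} has this distortion but does not keep the letters of the word in order. The random walk of~\cite{CGK} keeps them in order, with quadratic distortion. By the lower bound of~\cite{OAI2} for embeddings into $L_1$, the value of $D$ is optimal up to the constant in the exponent.

Theorem~\ref{th:main} bounds the size of the sketches only. We do not analyse running time or working memory, and the encoder is not a streaming algorithm.

\subsection{Techniques}
After padding, two words at distance $k$ share a system of coordinates and differ at $k\cdot n^{o(1)}$ of them. Any description of a padded word that changes little under one edit can then be compressed by sparse recovery, however long the description is. Section~\ref{sec:pad} constructs the padding.

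Fix a small constant $\eta$. The decoder cuts $x$ into $N\approx n^\eta$ pieces with roughly $k/N$ mismatches each. From $N^{\Oh(1)}$ bits it learns where the pieces are, together with the distances between nearby subwords of $x$ and between nearby subwords of $y$. This takes care of periodicity. It still lacks the precise distances between pieces of $x$ and subwords of $y$. These are instances of the same problem at scale $k/N$, and we sketch them recursively.

Section~\ref{sec:est} shows that a small sample of the instances, drawn without looking at the words, is enough. Minimising over sampled costs directly would underestimate the distance. We therefore improve the estimates in passes: an online learning rule chooses the alignment from earlier passes, and fresh samples evaluate it. For a sampled pair of subwords to be present in both sketches, each sketch keeps about $\sqrt N$ smaller sketches that do not cancel. Up to factors $n^{o(1)}$, Section~\ref{sec:rec} thus obtains the recurrence $S(k)\le N^5+\sqrt N\,S(k/N)$, and $S(k)\le N^5+S(k/N)$ in the one-sided case. Section~\ref{sec:proof} solves it.

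Several ingredients come from earlier work. The padding follows the recursion on shifted windows of~\cite{OR}, combined with correlated sampling and random partitions as in~\cite{Cha,AIK}. Sampling on a tree of subwords is from~\cite{AKO}, and the observation that an optimal alignment is nearly straight at most scales is from~\cite{MR}. We do not claim the plan of refining estimates in passes by an online rule as new; to our understanding it is also the plan of~\cite{OAI1}. We need a version whose sample is oblivious and is shared between two encoders, and we prove it in full. Matching a fine grid against a coarse one is familiar from~\cite{Batu,CS,SSU,CGKKP}, and forcing the recovery of a record by stamping it with a fingerprint is from~\cite{BZ,KS}. The only result on edit distance that we use as a black box is the exact sketch of~\cite{KS}.

\section{Paddings}\label{sec:pad}
We first show how to select an element of a set so that close sets give close elements.

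\begin{lemma}\label{lm:sel}
There is a random map $\Sel$ that picks an element from every set of $t$ words of length $m$, with the following property. If $A=\{a_1,\dots,a_t\}$, $A'=\{a'_1,\dots,a'_t\}$ and $\bar d=\frac1t\sum_i\ham(a_i,a'_i)$, then $\Ex[\ham(\Sel(A),\Sel(A'))]=\Oh(\log^2(2mt))\cdot\bar d$.
\end{lemma}
\begin{proof}
Let $\lambda=C\log(2mt)$ for a large constant $C$, and let $j^*$ be the least integer with $2^{j^*}>\lambda m$. Draw a sequence of independent uniform coordinates. For $0\le j\le j^*$, let $\mathcal P_j$ partition all words by their letters at the first $2^j$ drawn coordinates. Give every class $Z$ of every partition an independent exponential variable $\xi_Z$. Start from the set of all words. In step $j$, move to the subclass $Z\in\mathcal P_j$ that minimises $\xi_Z/|A\cap Z|$. Finally, output the lexicographically first element of $A$ in the last class. A class $Z$ is visited with probability $|A\cap Z|/t$.

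Suppose that the runs on $A$ and $A'$ are in the same class, and that they choose the next class with distributions $p$ and $p'$. Both choose $Z$ with probability at least $\min(p_Z,p'_Z)/\sum_{Z'}\max(p_{Z'},p'_{Z'})$. Hence they separate with probability at most $\|p-p'\|_1$. Given the partitions, they first separate in step $j$ with probability at most
\[\frac2t\sum_{Z\in\mathcal P_j}\big||A\cap Z|-|A'\cap Z|\big|\le\frac4t\,\big|\{i:\mathcal P_j\text{ separates }a_i\text{ and }a'_i\}\big|.\]
The expectation of the right-hand side is at most $4\cdot2^j\bar d/m$.

With probability at least $1-1/(mt)$, for every $j$, any two words of $A\cup A'$ in the same class of $\mathcal P_j$ are at distance at most $\lambda m/2^j$. Then runs that first separate in step $j$ end at distance at most $2\lambda m/2^j$, and runs that never separate end at the same word. So the expected distance is at most $8\lambda(j^*+1)\bar d+1/t$. It remains to note that $\bar d\ge1/t$ unless $A=A'$.
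\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pad}]
Let $B=2^{\lceil\sqrt{\log n\log\log n}\rceil}$. We construct maps $\varphi_j$, with distortion $D_j$, for words of length at most $2B^j$. The map $\varphi_0$ appends blanks up to length $2$.

To define $\varphi_{j+1}(x)$, put $t=B^j$. For $-1\le v<2B$, consider the set
\[A_v=\big\{\,1^s0^{t-s}\ \varphi_j\big(x[vt+s,\ vt+s+2t)\big)\ :\ 0\le s<t\,\big\},\]
where windows are truncated to $x$. Let $s_v$ be the shift of $\Sel(A_v)$. Let $c_v$ be $vt+s_v$ clamped to $[0,|x|]$, and let $c_{2B}=|x|$. In the selected padded window keep the first $c_{v+1}-c_v$ letters and turn the others into blanks. The concatenation of the results is $\varphi_{j+1}(x)$. It is a padding of $x$, and the padded length grows by a factor $2B+1$.

By the triangle inequality it suffices to consider one edit. Let $y$ be $x$ with a letter inserted at position $i$; a substitution is similar and simpler. We pair the elements of the sets $A_v$ of the two words.
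\begin{itemize}
\item If $(v+3)t\le i$, the sets are equal.
\item If $vt\ge i$, pair shift $s$ in $x$ with shift $(s+1)\bmod t$ in $y$. One pair is at distance at most $5t$ and the others are at distance $1$, so $\bar d\le6$.
\item For the at most three remaining $v$, pair equal shifts. The windows are at edit distance at most $2$, so $\Ex[\bar d]\le2D_j$.
\end{itemize}
By Lemma~\ref{lm:sel}, the selected elements are at total expected distance $\Oh(\log^2n)(D_j+B)$. This total includes the differences of the shifts, and $c_v$ moves by at most one more than $s_v$ does. If we keep the first $a$ letters of a padded word $X$ and the first $a'$ letters of $X'$, the results are at distance at most $2\ham(X,X')+|a-a'|$. Therefore $D_{j+1}=\Oh(\log^2n)(D_j+B)$. Taking $j=\lceil\log_Bn\rceil$ proves the theorem.
\end{proof}

\section{Oblivious sampling}\label{sec:est}
Fix constants $\eta,\eps\in(0,1/4]$ and let $n$ be large. Hidden constants may depend on $\eta$ and $\eps$. For the rest of the paper, put
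\[\tau=\lceil\log\log n\rceil,\qquad E=2^{\lceil\log^{0.6}n\rceil}.\]
Let $b$ be the largest power of two not exceeding $\log^{0.05}n$, and let $N=b^h$ be the largest power of $b$ not exceeding $n^\eta$. Then $h=\Theta(\log n/\tau)$, $E=n^{o(1)}$ and $D\log^{\Oh(1)}n=o(E)$.

Consider words $x=x_1\cdots x_N$ and $y$ of length $\Oh(n)$, and a number $f>0$. The pieces $x_t$ sit at the leaves of a complete $b$-ary tree. For a node $v$, let $|v|$ be the number of its leaves and $x_v$ the concatenation of their pieces. An \emph{entry} is an interval $e=[p,p')$ with integers $0\le p\le p'\le|y|$. Containment of entries is defined through their endpoints. A \emph{split} of $e$ is a partition into consecutive, possibly empty, entries. Put
\[g_v(e)=\ed(x_v,y[e])+f|v|.\]
This function is $1$-Lipschitz in each endpoint of $e$. It equals the minimum of $\sum_ug_u(e_u)$ over the splits of $e$ among the children $u$ of $v$. Fix an optimal alignment of $x$ and $y$. It assigns an entry $e_v^*$ to every node, and the numbers $g_v:=g_v(e_v^*)$ add up over children. We wish to estimate $g_{\rm root}$.

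\begin{definition}[Instance]\label{def:inst}
An instance gives the algorithm $|y|$, $f$ and the following data.
\begin{enumerate}
\item Lengths $\ell_t$ with $\big|\ell_t-|x_t|\big|\le\eps f/2$. We write $\ell_v$ for their sum over the leaves of $v$.
\item \emph{Crude values} $c_t(e)\ge g_t(e)$ for all leaves and entries, with $c_t(e_t^*)\le g_t+E^6f$.
\item A non-decreasing map $\lab$ from the integers to a set $\{0,\dots,m\}$ of \emph{labels}, where $m\le n^2$. We put $\lab([p,p'))=[\lab(p),\lab(p'))$.
\item Label intervals $I_v\subseteq I_v^+$ for all nodes, each contained in the corresponding interval of the parent. The intervals $I_u$ of siblings are disjoint.
\item A division of the nodes into \emph{long} and \emph{short}. Children of short nodes are short. The intervals $I_u^+$ of long siblings cover every label at most three times.
\end{enumerate}
The instance also has hidden \emph{precise values} $o_t(e)\ge g_t(e)$, with $o_t(e_t^*)\le(1+\eps)g_t$. We write $d(t)$ for the number of short proper ancestors of a leaf $t$.
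\end{definition}

\begin{theorem}\label{th:est}
There are random sets of \emph{$\pi$-active} labels, growing with $\pi>0$ and independent of the instance, such that every label is $\pi$-active with probability at most $\pi\cdot n^{o(1)}$ and the following holds. There is an algorithm that with probability $1-o(1)$ outputs a number between $g_{\rm root}$ and $(1+20\eps)g_{\rm root}$. It reads $o_t(e)$ only if all labels of $I_t\cup(\lab(e)\cap I_t^+)$ are $(b^{d(t)/2}/N)$-active.
\end{theorem}

The algorithm is a recursive procedure $\Est(v,e,r)$, where $r\in\{0,\dots,R\}$ is called the \emph{pass}. The number $R=\Oh(h/\tau)$ is fixed at the end of the section.

\subsection{Probes and active labels}
Let $Q=\lceil\log^{14}n\rceil$ and $q=\tau^{30}$. A call $\Est(v,e,r)$ can recurse in two ways.
\begin{itemize}
\item It may take up to $Q$ \emph{old samples}. An old sample is the vector of results of $\Est(u,e',r')$ for all $e'\subseteq e$, where $u$ is $v$ or a child of $v$, and $r'<r$.
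\item It may make up to $q$ \emph{probes}. A probe specifies entries $\Phi_u\subseteq e$ for some of the children, covering every position at most three times. It returns at most one of these children, each with probability exactly $c_0/b$ for an absolute constant $c_0>0$. For the returned child $u$ it provides $q$ samples of the vector $(\Est(u,e',r))_{e'\subseteq\Phi_u}$.
\end{itemize}
We implement the probes with public coins.

A \emph{cell} is an interval $[a2^i,(a+2)2^i)$ with integers $a,i\ge0$ and $2^i\le2m$. The cell of a non-empty label interval $I$ has $2^{i-1}<|I|\le2^i$ and $a=\lfloor\min I/2^i\rfloor$. It contains $I$ and is less than four times as long. An empty interval that belongs to the $t$-th child receives the $t$-th of $b$ dummy cells, which contain no label. So if intervals attached to the children cover every label at most three times, then only $\Oh(1)$ children share a cell.

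An \emph{address} is a sequence of steps. A step is an \emph{old step} with an index in $[Q]$, a \emph{side step} with an index in $[Q]$, or a \emph{probe step} $(\iota,C,\iota')$ with $\iota,\iota'\in[q]$ and a cell $C$. An address has at most one side step. For each address $\omega$, index $\iota$ and cell $C$ there is an independent public coin $(\omega,\iota,C)$. It shows heads with probability $1/b$ if $\omega$ has no side step, and $1/\sqrt b$ otherwise. The coin of a probe step $(\iota,C,\iota')$ is $(\omega,\iota,C)$, where $\omega$ is the part of the address before that step.

A call at a long node holds one address, initially empty. When the recursion first reaches a short node, it appends two different side steps. From then on a call holds an $x$-address and a $y$-address, and extends both. An old sample appends the old step whose index encodes $u$, $r'$ and the number of the sample. In probe number $\iota$, a child $u$ is a \emph{hit} in the following cases.
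\begin{itemize}
\item The nodes $v$ and $u$ are long, and the coin for the cell of $I_u^+$ shows heads.
\item The node $v$ is short, and two coins show heads: that of the $x$-address for the cell of $I_u$, and that of the $y$-address for the cell of $\lab(\Phi_u)\cap I_u^+$.
\item The node $v$ is long, $u$ is short, and a private coin of bias $1/b$ shows heads.
\end{itemize}
In the first two cases, sample number $\iota'$ appends the probe steps with these cells. In the third case, it appends only the two side steps, whose indices encode $(\iota,\iota')$.

Each specified child is a hit with probability $1/b$. Given that $u$ is a hit, the expected number of hits is $\Oh(1)$, because only $\Oh(1)$ children share a coin with $u$. By Jensen's inequality, a uniformly chosen hit is $u$ with probability at least $c_0/b$. The algorithm knows this probability, and lowers it to exactly $c_0/b$ by rejection.

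Different samples and different probes use disjoint sets of coins. The samples of a probe do not use the coins that selected the child. Hence all of them are independent. The distribution of a sample vector does not depend on the addresses with which it is computed.

Call a label \emph{$\pi$-active} if there is an address with the following properties. It has at most $R+1$ old steps and at most $h$ probe steps. Its cells contain the label and have non-increasing lengths. All its coins show heads, and the product of their biases is at most $\pi b^{R+2}$.

\begin{lemma}\label{lm:active}
A label is $\pi$-active with probability at most $\pi\cdot n^{o(1)}$. If a recursion started at the root in pass $R+1$ reaches a call $\Est(t,e,r)$ at a leaf, then all labels of $I_t\cup(\lab(e)\cap I_t^+)$ are $(b^{d(t)/2}/N)$-active.
\end{lemma}
\begin{proof}
A label lies in at most two cells of each length. So the number of candidate addresses is at most
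\[2^{\Oh(h)}\,Q^{R+2}\,q^{2h}\binom{h+\Oh(\log n)}{h}=2^{\Oh(h\log\tau)}=n^{o(1)}.\]
Since $b^{R+2}=n^{o(1)}$, a union bound gives the first claim.

Along a branch of the recursion, the intervals that define the cells of an address are nested. They contain $I_t$ in the $x$-address, $\lab(e)\cap I_t^+$ in the $y$-address, and both before the side step. The branch descends $h-d(t)$ times from long nodes and $d(t)$ times from short nodes. All but at most $R+2$ of the descents append a probe step. So the product of the biases is at most $b^{-(h-d(t))-d(t)/2+R+2}$.
\end{proof}

\subsection{Taking minima without bias}
For a vector $z$, let $[z]_\Delta$ be the vector with coordinates $\min(z_i,\ \min_jz_j+\Delta)$. Inequalities between vectors are coordinatewise. Put
\[\theta=\tau^{-5},\qquad\delta=\tau^{-10},\qquad\nu=\log^{-2}n.\]

\begin{lemma}\label{lm:flat}
Let $Z\in[0,B]^M$ be a random vector with mean $z$, and let $0<\Delta\le B$. From $\Oh\big((B/\Delta)^2\log\frac{MB}{\nu\Delta}\big)$ independent samples of $Z$ one can compute $Z'\in[0,2B]^M$ with $[z]_\Delta\le\Ex[Z']\le[z]_{2\Delta}+\nu\Delta$.
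\end{lemma}
\begin{proof}
By Hoeffding's inequality, the empirical mean $\hat z$ is within $\Delta/4$ of $z$ in every coordinate, except with probability $\nu\Delta/(2B)$. Let $j$ minimise $\hat z_j$, and take a fresh sample $Z$. Put $Z'_i=Z_j+\Delta$ if $\hat z_i\ge\hat z_j+3\Delta/2$, and $Z'_i=Z_i$ otherwise. Given $\hat z$, the mean of $Z'_i$ is $z_j+\Delta$ or $z_i$, which proves the lower bound. If $\hat z$ is accurate, then in both cases this mean is at most $z_i$ and at most $\min z+2\Delta$.
\end{proof}

The next lemma uses multiplicative weights~\cite{FS}. Mixing in the previous minimum makes its error independent of the number of rounds.

\begin{lemma}\label{lm:learn}
Consider a layered graph with $b'$ layers of edges, where $b'$ is a power of two, at most $M$ vertices per layer, and a path from a source to a sink. Edge weights $a^1,\dots,a^J$ with values in $[0,B]$ arrive in rounds. In every round, the weights within one layer differ by at most $\Delta$. Put $a^0\equiv B$. From $a^1,\dots,a^{r-1}$ one can compute an affine function $F^r$ such that:
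\begin{enumerate}
\item $F^r(a)$ is a convex combination of sums along source--sink paths, in which each edge contributes its weight in one of $a,a^0,\dots,a^{r-1}$;
\item every source--sink path $P$ satisfies $\sum_rF^r(a^r)\le\sum_ra^r(P)+b'\log b'\cdot(\theta B+\Delta\ln M/\theta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We define $F^r_{ij}$ for every dyadic group of layers and every connected pair $i,j$ of its end vertices. For a single layer, it is the weight of the edge. For a group of $s\ge2$ layers, let $k$ range over the middle vertices of the paths from $i$ to $j$. Put $l^r_k=F^r_{ik}(a^r)+F^r_{kj}(a^r)$, $\mu^r=\min_kl_k^r$ and $\mu^0=sB$. Let $p^r$ be the distribution with $p^r_k$ proportional to $\exp(-\frac{\theta}{s\Delta}\sum_{r'<r}l_k^{r'})$, and define
\[F^r_{ij}(a)=(1-\theta)\sum_kp_k^r\big(F^r_{ik}(a)+F^r_{kj}(a)\big)+\theta\mu^{r-1}.\]
The first property follows by induction. So does the fact that, for a fixed group and round, all the values $F^r_{ij}(a^r)$ lie in one interval of length $s\Delta$. Hence the losses $\xi_k^r=(l_k^r-\mu^r)/(s\Delta)$ lie in $[0,1]$.

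The potential $\sum_k\exp(-\theta\sum_{r'\le r}\xi^{r'}_k)$ starts at no more than $M$. In round $r$ it is multiplied by at most $\exp(-\theta(1-\theta)\langle p^r,\xi^r\rangle)$. Therefore $(1-\theta)\sum_r\langle p^r,\xi^r\rangle\le\sum_r\xi_k^r+\ln M/\theta$ for every $k$, that is,
\[\sum_r\big((1-\theta)\langle p^r,l^r\rangle+\theta\mu^r\big)\le\sum_rl_k^r+s\Delta\ln M/\theta.\]
Replacing $\mu^r$ by $\mu^{r-1}$ adds at most $\theta sB$ to the left-hand side. Summing over the dyadic groups along $P$ gives the second property.
\end{proof}

A choice between two numbers is a special case: take two disjoint paths of two edges, and give each edge half of the corresponding number.

\subsection{The estimator}
Write $W_v^r(e)$ for the expected result of $\Est(v,e,r)$. In pass $0$, the result is the minimum of $\sum_tc_t(e_t)$ over the splits of $e$ among the leaves of $v$. At a leaf $t$ in a pass $r\ge1$, the result is the minimum of $\min(o_t(e'),c_t(e'))+|e|-|e'|$ over $e'\subseteq e$.

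The passes $1,\dots,R$ are divided into \emph{epochs}. During an epoch with passes $r_0+1,\dots,r_0+J$, we write
\[U_v(e)=\min\{W_v^{r'}(e')+|e|-|e'|\ :\ r'\le r_0,\ e'\subseteq e\}\]
for the best bound from the earlier epochs.

\begin{algo}[$\Est(v,e,r)$ for an internal node $v$, an entry $e$ with endpoints $p_0,p_b$, and $r\ge1$]\label{alg}\
\begin{enumerate}
\item \emph{History.} Let $u$ be $v$ or a child, and let $r'<r$. Average $\lceil\log^{12}n\rceil$ old samples and multiply by $1+\nu/2$. This gives estimates $\widehat W_u^{r'}(e')$ for all $e'\subseteq e$. Define $\widehat U$ from $\widehat W$ as $U$ is defined from $W$. Put $\sigma=\widehat U_v(e)$ and $\Delta=\delta\sigma/b$.

\item \emph{Band.} Let $u_1,\dots,u_b$ be the children. Define the straight cuts
\[\bar p_t=p_0+\ell_{u_1}+\dots+\ell_{u_t}+\tfrac tb(|e|-\ell_v).\]
Divide $\{p_0,\dots,p_b\}$ into buckets of $\lceil\nu\sigma/b\rceil$ consecutive integers, the last possibly smaller. The \emph{band} is a layered graph with source $\{p_0\}$ and sink $\{p_b\}$. For $0<t<b$, its vertices in layer $t$ are the buckets with a point within $\Delta/8$ of $\bar p_t$. Vertices $V,V'$ in layers $t-1,t$ with $\min V\le\min V'$ define the entry $e'=[\min V,\max V')$. They are joined by an edge if $\widehat U_{u_t}(e')\le\tau\sigma/b$. If no path joins the source to the sink, let $F^{r'}\equiv\sigma$ for all $r'$ and go to step 4.

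\item \emph{Band samples.} Let $\Phi_u$ be the smallest entry that contains the entries of all edges of a child $u$. Call $u$ \emph{thin} if $|\Phi_u|\le2\Delta$. Edges of a thin child always have weight $\ell_u+(1+\eps/2)f|u|+2\Delta$. For the other children, and an earlier pass $r'$ of the epoch, the weights are $a_u^{r'}=[\widehat W_u^{r'}]_{2\Delta}$, where the vector is indexed by the edges of $u$. Lemma~\ref{lm:learn}, with $B=7\tau\sigma/b$ and $2\Delta$ in place of $\Delta$, gives $F^r(a)=\lambda_0+\sum_{u\text{ not thin}}\langle\lambda_u,a_u\rangle$.

To take a \emph{band sample}, probe the children that are not thin. If $u$ is returned, apply Lemma~\ref{lm:flat} with parameter $\Delta$ to its samples, restricted to its edges, and output $\lambda_0+(b/c_0)\langle\lambda_u,Z'\rangle$. If no child is returned, output $\lambda_0$.

\item \emph{Choice.} Let $M^{r'}$ be the smaller of $\sigma$ and the minimum of $\sum_u\widehat W_u^{r'-1}(e_u)$ over all splits of $e$. For the earlier passes $r'$ of the epoch, form the pairs $z^{r'}=[(F^{r'}(a^{r'}),M^{r'})]_{2\delta\sigma}$. Their coordinates are at most $(1+2\delta)\sigma$. With this bound, Lemma~\ref{lm:learn} gives an affine function $H^r$ of a pair. Apply Lemma~\ref{lm:flat} with parameter $\delta\sigma$ to the random pair (band sample, $M^r$), and evaluate $H^r$ on the result. If the band has no path, a band sample is the constant $\sigma$.

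\item \emph{Output.} With the history fixed, average $\tau^4$ independent outcomes of step 4. Truncate the average at $2\sigma$ and add $2\nu\sigma$.
\end{enumerate}
\end{algo}

The probes are legal. Indeed, all points of the vertices in layer $t$ are within $\Delta/4$ of $\bar p_t$. The minima of the vertices on one path form a split of $e$, and $\Phi_u$ extends the part of $u$ by at most $\Delta/2$ on each side. If $u$ is not thin, its part is longer than $\Delta$. So no position is covered more than three times.

We analyse an idealised procedure, in which an estimate that violates
\begin{equation}\label{eq:hist}
W_u^{r'}(e')\le\widehat W_u^{r'}(e')\le(1+\nu)W_u^{r'}(e')
\end{equation}
is replaced by $W_u^{r'}(e')$. The expectations $W$ refer to the idealised procedure. Each of its results is either deterministic or lies in $[2\nu U_v(e),6U_v(e)]$. By Hoeffding's inequality, an estimate is replaced with probability at most $\exp(-\log^3n)$. The whole recursion makes $\exp(\Oh(\log^2n))$ calls. So the real and the idealised procedures agree with probability $1-o(1)$.

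The history in pass $r$ is distributed as a prefix of one history that covers the whole epoch. Since we only compare expectations, we may use this single history for all passes of the epoch. Then $\sigma$ and the band do not depend on the pass, and $a^r$ and $z^r$ are defined for the current pass too.

\begin{lemma}\label{lm:valid}
We have $W_v^r(e)\ge g_v(e)$. For $r\ge1$, the result is at most $6U_v(e)$, and $W_v^r(e)\le(1+3\delta)U_v(e)$. Given the history, the expected result of Algorithm~\ref{alg} is at most $H^r(z^r)+4\nu\sigma$.
\end{lemma}
\begin{proof}
We use induction on the pass and the height. The claims are immediate in pass $0$ and at the leaves. By induction and the Lipschitz property, $\widehat U\ge U\ge g$.

For a thin child $u$ and $e'\subseteq\Phi_u$ we have $\big|\ed(x_u,y[e'])-|x_u|\big|\le2\Delta$. Hence
\begin{equation}\label{eq:thin}
g_u(e')\le\ell_u+(1+\eps/2)f|u|+2\Delta\le(1+\eps)g_u(e')+4\Delta.
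\end{equation}
By~\eqref{eq:thin}, the induction hypothesis and the condition on edges, all weights and all samples on edges are at most $B$. The coefficients in each $\lambda_u$ are non-negative and sum to at most $1$. So band samples lie in $[0,\Oh(\tau\sigma)]$. A layer has $\Oh(1/\nu)$ vertices. Hence each use of Lemma~\ref{lm:flat} takes $\Oh(\tau^{23})$ samples, and the limits $q$ are respected.

Fix the history. The mean of a band sample is $F^r(\bar a)$, where for the children that are not thin
\[[W_u^r]_\Delta\le\bar a_u\le[W_u^r]_{2\Delta}+\nu\Delta\le a_u^r+\nu\Delta.\]
Thus $F^r(\bar a)\le F^r(a^r)+\nu\sigma$, and an outcome of step 4 has mean at most $H^r(z^r)+2\nu\sigma$. Since $H^r(z^r)\le(1+2\delta)\sigma$, the upper bounds follow.

On the edges of one child, $g_u$ varies by at most $\Delta$. So $[\cdot]_\Delta$ and $[\cdot]_{2\Delta}$ preserve the property of being at least $g_u$. Consequently $\bar a$, the earlier weights and the constant $B$ all have this property. The entries on a path exceed a split of $e$ by at most $\nu\sigma$ in total. By the first part of Lemma~\ref{lm:learn}, $F^r(\bar a)$ and all $F^{r'}(a^{r'})$ are at least $g_v(e)-\nu\sigma$. Also $M^{r'}\ge g_v(e)$. Hence an outcome of step 4 has mean at least $g_v(e)-\nu\sigma$. The average in step 5 exceeds $2\sigma$ with probability $\exp(-\Omega(\tau^2))$. So the truncation lowers its mean by at most $\nu\sigma$, and the added $2\nu\sigma$ covers both losses.
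\end{proof}

\subsection{Convergence}
Consider an epoch of length $J$, where $b^7\le J\le\log n$. Put $\alpha=1/(\tau^2J)$ and $\beta=b^6/J$. For a node $v$ define
\[s_v=|e_v^*|-\ell_v,\quad w_v=E^7f|v|,\quad\tilde g_v=2g_v-s_v^2/g_v,\quad\psi_v=\tilde g_v^{\,1-\beta}w_v^\beta,\quad\Psi_v=(1+\alpha)^{\mathrm{height}(v)}\psi_v.\]
Since $|s_v|\le g_v$, we have $g_v\le\tilde g_v\le2g_v$. In particular, $g_v\le\Psi_v$ whenever $g_v\le w_v$. The potential $\psi$ drops unless the optimal alignment spreads both its cost $g_v$ and its drift $s_v$ evenly over the children.

\begin{lemma}\label{lm:pot}
The children $u$ of a node $v$ satisfy $\sum_u\psi_u\le\psi_v$. Call $v$ \emph{regular} if $\sum_u\psi_u>(1-\beta b^{-5})\psi_v$. Every child of a regular node has $g_u=\Theta(g_v/b)$, $\Psi_u=\Theta(\Psi_v/b)$ and $|s_u-s_v/b|=\Oh(b^{-5/2}g_v)$.
\end{lemma}
\begin{proof}
Let $V=\sum_u\frac{g_u}{g_v}\big(\frac{s_u}{g_u}-\frac{s_v}{g_v}\big)^2$, so that $\sum_u\tilde g_u=\tilde g_v-g_vV$. Let $\pi_u=\tilde g_u/\sum_{u'}\tilde g_{u'}$. The function $\pi\mapsto b^{-\beta}\pi^{1-\beta}$ has second derivative at most $-\beta/4$ on $(0,1]$. Therefore
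\[\frac{\sum_u\psi_u}{\psi_v}=\Big(1-\frac{g_vV}{\tilde g_v}\Big)^{1-\beta}\sum_ub^{-\beta}\pi_u^{1-\beta}\le\Big(1-\frac V4\Big)\Big(1-\frac\beta8\sum_u(\pi_u-1/b)^2\Big).\]
This proves the first claim. At a regular node it gives $V=\Oh(b^{-5})$ and $\pi_u=1/b\pm\Oh(b^{-5/2})$. The bounds on $g_u$ and $\Psi_u$ follow, and then $s_u/g_u=s_v/g_v\pm\Oh(b^{-2})$. As $\tilde g/g=2-(s/g)^2$, we obtain $g_u=(1\pm\Oh(b^{-3/2}))g_v/b$. Multiplying the last two estimates gives the bound on $s_u$.
\end{proof}

\begin{lemma}\label{lm:epoch}
Let $A\ge1$, and suppose that $U_v(e_v^*)\le A\Psi_v$ for all nodes with $g_v\le w_v$. Let $\overline W$ be the average of $W^r$ over the epoch. Then for every node $v$ and every $e\supseteq e_v^*$, with \emph{excess} $\rho=|e|-|e_v^*|$,
\[\overline W_v(e)\le(1+\eps)g_v+\eps A\Psi_v+b^3\rho.\]
\end{lemma}
\begin{proof}
We use induction on the height. At a leaf, $\overline W_t(e)\le o_t(e_t^*)+\rho$. At an internal node, $\overline W_v(e)\le(1+3\delta)U_v(e)$ and $U_v(e)\le U_v(e_v^*)+\rho$. If $g_v>w_v$, then pass $0$ gives $U_v(e_v^*)\le(1+1/E)g_v$, and the claim follows. Otherwise, it follows at once if $U_v(e)\le\eps A\Psi_v/2$ or if $\rho\ge A\Psi_v/b^2$. In the remaining case,
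\[\sigma=\Theta(A\Psi_v),\qquad g_v=\Oh(\sigma),\qquad\rho=\Oh(\sigma/b^2).\]
Fix the history. Let $e_u\supseteq e_u^*$ be entries inside $e$ with total excess at most $\rho+2\nu\sigma$. By~\eqref{eq:hist} and induction,
\begin{equation}\label{eq:sum}
\frac1J\sum_r\sum_u\widehat W_u^r(e_u)\le\Sigma+\Oh(b^3\nu\sigma),\quad\text{where }\ \Sigma=(1+\eps)g_v+\eps A\sum_u\Psi_u+b^3\rho.
\end{equation}
Note that $b^3\nu=o(\tau^{-3}/J)$. By Lemmas~\ref{lm:valid} and~\ref{lm:learn}, the expected result, averaged over the epoch, is at most
\begin{equation}\label{eq:two}
\min\Big(\frac1J\sum_rF^r(a^r),\ \frac1J\sum_rM^r\Big)+\Oh(\tau^{-3}\sigma/J).
\end{equation}

\emph{The node is not regular.} Split $e$ at the inner cuts of the optimal alignment. In the first pass of the epoch, $M^r\le\sigma$. In the later passes, $M^r\le\sum_u\widehat W_u^{r-1}(e_u)$. By~\eqref{eq:sum}, the quantity~\eqref{eq:two} is at most $\Sigma+\Oh(\sigma/J)$. The claimed bound exceeds $\Sigma$ by at least $\eps A\Psi_v\beta b^{-5}=\Omega(b\sigma/J)$, which is enough.

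\emph{The node is regular.} By Lemma~\ref{lm:pot}, the $t$-th optimal cut is within $\Oh(\rho+b^{-3/2}g_v)\le\Delta/8$ of $\bar p_t$. The buckets of these cuts define entries $e_u\supseteq e_u^*$ with total excess at most $\rho+2\nu\sigma$. They form a path in the band, because
\[U_u(e_u)\le\max(A\Psi_u,2g_u)+\rho+2\nu\sigma=\Oh(\sigma/b).\]
By~\eqref{eq:thin}, the weight of a thin child is at most $(1+\eps)g_u+4\Delta\le(1+\eps)g_u+\eps A\Psi_u$. So the right-hand side of~\eqref{eq:sum} bounds the average weight of this path. The error term of Lemma~\ref{lm:learn} is $\Oh(\tau^2(\theta+\delta/\theta)\sigma)=\Oh(\tau^{-3}\sigma)$. Hence~\eqref{eq:two} is at most $\Sigma+\Oh(\tau^{-3}\sigma/J)$. The claimed bound exceeds $\Sigma$ by at least $\eps A\Psi_v\alpha/2=\Omega(\tau^{-2}\sigma/J)$, which is enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:est}]
Let $T=2h/\tau^2$. Since $w_v\le E^7g_v$ and $b^7\log E=o(T)$, we have $\Psi_v\le2\exp(T/J)g_v$. By Lemma~\ref{lm:epoch}, one epoch turns the hypothesis with $A$ into the hypothesis with $2+\eps A$. So $\Oh(1+\log A)$ epochs bring $A$ down to $3$.

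Start with $J=b^7$. Pass $0$ gives the hypothesis with $A=2E^6$, and we reach $A=3$ in $o(T)$ passes. While $J<T$, double $J$. The hypothesis then holds for the new potential with $A=6\exp(2T/J)$, and we return to $A=3$ in $\Oh(T)$ passes. There are $\Oh(\tau)$ doublings. Once $J\ge T$, one more epoch gives $\overline W_{\rm root}(e^*_{\rm root})\le(1+18\eps)g_{\rm root}$. This schedule does not depend on the instance, and it has $R=\Oh(\tau T)=\Oh(h/\tau)$ passes.

Finally, run step 1 at the root in pass $R+1$, with $e=[0,|y|)$, and output $\min_r\widehat W^r_{\rm root}(e)$. The theorem follows from~\eqref{eq:hist} and Lemmas~\ref{lm:active} and~\ref{lm:valid}.
\end{proof}

\section{Recursive sketches}\label{sec:rec}
For the recursion, a sketch has to be stable under edits as well as short.

\begin{definition}
A \emph{$(k,\eps)$-sketch} is a sketch of fixed length whose decoder returns $\min(\ed(x,y),k)$ up to additive error $\eps k$, with probability at least $1-n^{-6}$. It has \emph{cost} $S$ if its length is at most $S$ and one edit of the word changes at most $S/k$ of its bits in expectation.
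\end{definition}

\begin{observation}\label{obs:scales}
Let $\eps\le1/10$ and let $k_0\le k_1$ be powers of two. Together, $(k',\eps)$-sketches for all powers of two $k'\in[k_0,k_1]$ give $d=\min(\ed(x,y),k_1)$ up to error $\eps\max(5d,k_0)$.
\end{observation}
\begin{proof}
Use the smallest $k'$ whose estimate is at most $k'/2$, or $k_1$ if there is none. Then $\min(\ed(x,y),k')=d$. Moreover, either $k'=k_0$ or $d\ge(1/2-\eps)k'/2\ge k'/5$.
\end{proof}

Let $k$ be a power of two with $n^{2\eta}\le k\le2n$. Put
\[K=kE,\qquad\Lambda=2^{i_1}=kE^2,\qquad\gamma=\frac{k}{NE},\qquad2^{i_0}=\frac\gamma E,\qquad\Gamma=E^{18}\gamma.\]
Here $K$ will bound the number of mismatches, $\Lambda$ the shift of an alignment, and $\gamma$ the error that we tolerate in one piece. Note that $N\gamma=k/E$ and $\Lambda/\gamma=NE^3$. This section proves the following.

\begin{theorem}\label{th:rec}
Let $\eps'>0$ be a sufficiently small constant. Suppose that two-sided $(k',\eps')$-sketches of cost $S\le n^{\Oh(1)}$ exist for all powers of two $k'\in[\gamma,\Gamma]$. Then there is a two-sided $(k,300\eps')$-sketch of cost $(N^5+\sqrt N S)\,n^{o(1)}$. The same holds for one-sided sketches, with cost $(N^5+S)\,n^{o(1)}$.
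\end{theorem}

We treat the two-sided case first. The \emph{small sketch} of a word is the tuple of its assumed sketches. All small sketches use the same randomness. Different random objects below are independent.

\subsection{Encoding}
Let $X=\varphi(x)$, and number its positions by the labels $1,\dots,m-1$. Blanks do not count as letters. For a label interval $I$, let $X_I$ be the word formed by the letters in $I$. The \emph{position} of a label is the number of letters before it. To \emph{round} an integer to a multiple of $G$, add a public uniform offset from $\{0,\dots,G-1\}$ and round down.

Let $i_2=3\lceil\log n\rceil$. Give every label an independent public \emph{level}, which is less than $i_2$ and is at least $j$ with probability $2^{-j}$ for $j<i_2$. The \emph{$j$-marks} of $X$ are $0$, $m$, and the labels of level at least $j$ that hold a letter. The $i_0$-marks are called \emph{fine}. For $i_0\le j\le i_2$, a \emph{$j$-block} is a half-open label interval between consecutive $j$-marks. Its children are the $(j-1)$-blocks inside it, and the only $i_2$-block is the root. The \emph{neighbourhood} of a $j$-block is the closed label interval that consists of it and of up to $E^{20}$ further $j$-blocks on each side.

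Let $L=C\log n$ for a large constant $C$. By Chernoff bounds, w.h.p.\ the levels are \emph{typical} for $X$: every $j$-block has at most $L2^j$ letters and at most $L$ children, and any $t$ consecutive letters include at most $L(1+t/2^j)$ $j$-marks. In particular, consecutive fine marks are at most $\gamma$ letters apart.

\begin{definition}[Records]
Blocks produce records of two kinds.
\begin{enumerate}
\item A $j$-block with $j\ge i_1$ produces a \emph{table}. A fine mark is \emph{visible} if it is among the $NE^5$ nearest fine marks, on either side, to an endpoint of a child. The table lists the endpoints of the block and the visible marks. It also lists the edit distances of all pairs of subwords of $x$ delimited by visible marks, rounded to multiples of $2^{i_0}$.
\item For a $j$-block with $j\ge i_0$, put $G_j=\min(2^j,\Lambda)$ and $\mu_j=\lceil\sqrt{\gamma G_j}\rceil$. Its \emph{windows} are the subwords of $x$, truncated to $x$, that start $s$ letters after the start of the block and have length $\lambda_1+\lambda_2\ge0$, where
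\begin{itemize}
\item $s$ is a multiple of $\gamma$ in $[0,\mu_j+\Gamma]$, or a multiple of $\mu_j$ in $[-EG_j,EG_j]$;
\item $\lambda_1$ is a multiple of $G_j$ within $E^{11}G_j$ of the number of letters of the block, this number being rounded to a multiple of $G_j$;
\item $\lambda_2$ is a multiple of $\gamma$ in $[-\Gamma,\Gamma]$.
\end{itemize}
If the left endpoint of the block is $\pi_j$-active, where $\pi_j=E^3\sqrt{\Lambda/G_j}/N$, then the small sketch of each window is a record.
\end{enumerate}
\end{definition}

For typical levels, the windows and the visible marks of a block lie in its neighbourhood. Also, all fine marks within $L^2\Lambda$ letters of an endpoint of a child are visible.

The \emph{name} of a record consists of its kind, $j$, the left endpoint of the block and, for a window, its parameters. The \emph{stamp} of a record is a public $\Oh(\log n)$-bit hash of the list of the fine marks in the neighbourhood of the block, with their letters. Numbers in records are written with fixed width. A record is stored as one key (name, stamp) and one key (name, stamp, index, bit) for each of its bits. The keys come from a universe of size $n^{\Oh(1)}$.

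\begin{lemma}\label{lm:sens}
Changing a padded word at one label changes at most $\kappa=(N^5+\sqrt NS)\,n^{o(1)}/k$ keys in expectation, provided that both words have at most $n$ letters.
\end{lemma}
\begin{proof}
There are $n^{\Oh(1)}$ keys, so levels that are not typical for both words contribute negligibly if $C$ is large. Otherwise, only the $n^{o(1)}$ blocks whose neighbourhoods contain the label are affected. A table has $N^4n^{o(1)}$ bits. A $j$-block has $\sqrt{G_j/\gamma}\,n^{o(1)}$ windows. So the expected number of its window records is $\pi_j\sqrt{G_j/\gamma}\,n^{o(1)}=n^{o(1)}/\sqrt N$.

With probability $E/\gamma$ the label has level at least $i_0$, and we pay for all records of the affected blocks. Otherwise, the blocks, the visible marks and the stamps stay the same. Each rounded number changes with probability $\Oh(E/\gamma)$. If it is the length of a block, we pay for all window records of that block. Every other window undergoes at most two edits, which change $Sn^{o(1)}/\gamma$ bits of its small sketch in expectation. The total is $(N^4+S/\sqrt N)\,n^{o(1)}/\gamma$.
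\end{proof}

We compress the keys with an expander code~\cite{SS}. Let $s=\lceil EK\kappa\rceil$. There is a bipartite graph from the universe of keys to $\Oh(s\log n)$ counters, with left degree $\Oh(\log n)$, in which every non-empty set of at most $2s$ keys has a counter adjacent to exactly one of its members. A random graph has this property. Each counter stores the number of adjacent keys of $X$ modulo $3$. If two sets of keys differ in at most $s$ elements, their counters determine these elements and the set to which each belongs.

We add the test of~\cite{KOR}. It consists of $\Oh(\log n)$ parities of the set of all pairs (label, symbol of $X$), where each parity includes each possible pair with probability $1/K$. The parities of $X$ and $Y$ w.h.p.\ distinguish $\ham(X,Y)\le K/2$ from $\ham(X,Y)>K$.

The sketch consists of the counters and parities of $\Oh(\log n)$ independent repetitions. By Theorem~\ref{th:pad} and Lemma~\ref{lm:sens}, it has the claimed cost. The decoder takes a median, so it suffices to show that one repetition succeeds with probability $1-o(1)$.

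\subsection{Recovering the instance}
Let $Y=\varphi(y)$. If the test reports a large Hamming distance, the decoder outputs $k$. When $\ed(x,y)\le k$, this happens with probability $\Oh(D/E)$. From now on, fix $X$ and $Y$ with $\ham(X,Y)\le K$.

A \emph{mismatch} is a label at which $X$ and $Y$ differ. It is \emph{marked} if its level is at least $i_0$. A marked mismatch is \emph{exposed} if, for some $i$ with $2^i\ge E^{17}\gamma$, it is within $2\cdot2^i/E^9$ letters of $X$ from an $i$-mark of $X$ other than $0$ and $m$. The following hold with probability $1-o(1)$.
\begin{enumerate}
\item The levels are typical for both words, and no two different lists have the same stamp. Among any $\gamma$ consecutive mismatches, at least one is marked. The small sketches are correct for all pairs of subwords of $x$ and $y$.
\item The two sets of keys differ in at most $s$ elements. This follows from Markov's inequality and Lemma~\ref{lm:sens}, applied to one mismatch at a time with erasures first.
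\item No mismatch has level at least $i_1$, because $K/\Lambda=1/E$. So $X$ and $Y$ have the same $j$-blocks for $j\ge i_1$.
\item There are at most $NE^4$ marked mismatches, since their expected number is at most $K/2^{i_0}=NE^3$.
\item At most $N/E^5$ marked mismatches are exposed. Indeed, for a given $i$, a mismatch is marked and exposed with probability $\Oh(2^{-i_0}E^{-9}+2^{-i})$. So their expected number is $\Oh(NL/E^6)$.
\end{enumerate}

If the neighbourhood of a block contains a marked mismatch, then the other word has no record with the same name and stamp. \emph{So the decoder recovers every record of such a block in full.} All fine marks of an $i_1$-block are visible in its table. By comparing the tables of $X$ and $Y$, the decoder finds all marked mismatches. Tables contain lengths, as distances to empty subwords. Adding these along the path from the root, the decoder learns up to error $\gamma$ the position of every mark that is visible in a block containing a marked mismatch.

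\subparagraph*{The pieces.}
Start from the root of $X$. Replace a block by its children as long as it has more than $E^5$ marked mismatches and is not an $i_0$-block. If the root is not replaced, then $\ed(x,y)\le2E^5\gamma=o(k)$ and the decoder outputs $0$. Otherwise we obtain at most $L^2N/E\le N$ blocks. Append empty intervals to get a partition $I_1,\dots,I_N$ of $[0,m)$. Each $I_t$ has at most $2E^5\gamma$ mismatches, or it is an $i_0$-block and has at most $\gamma$ letters of $X$.

Call a label \emph{near} a non-empty $I_t$ if it is within $3L\Lambda$ letters of an endpoint of $I_t$ in one of the words. Consider the lowest proper ancestor of $I_t$ that has a table. It contains a marked mismatch, so both of its tables are known, and the fine marks around every near label are visible in them. Hence the decoder knows the following up to error $\Oh(\gamma)$:
\begin{itemize}
\item[$(*)$] the positions in both words of the labels near $I_t$, and the distance between any two subwords of $x$, or any two subwords of $y$, whose endpoints are near $I_t$.
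\end{itemize}

Let $0=z_0\le\dots\le z_N$ be the positions in $Y$ of the borders of the partition, up to $\Oh(\gamma)$. Let $\lab(p)$ be the first fine mark of $Y$, visible in one of the tables above, whose estimated position is at least $p$. If there is none, let $\lab(p)=m$. For the tree node $v$ with leaves $t+1,\dots,t'$, put
\[I_v=I_{t+1}\cup\dots\cup I_{t'},\qquad I_v^+=\lab([z_t-\Lambda,z_{t'}+\Lambda)).\]
The node is long if $z_{t'}-z_t\ge\Lambda$, and short otherwise. Conditions 3--5 of Definition~\ref{def:inst} hold.

Suppose that $I_t$ is an $i$-block with $i>i_0$. The decoder \emph{keeps} it if, according to its estimates of positions in $X$:
\begin{enumerate}
\item[(a)] $I_t$ contains a marked mismatch;
\item[(b)] $2^i<E^{17}\gamma$, or all its marked mismatches are at least $2^i/E^9$ letters away from both endpoints;
\item[(c)] $d(t)=0$, or $|X_{I_t}|\le E^5\Lambda/b^{d(t)}$.
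\end{enumerate}
Put $x'_t=X_{I_t}$ if the block is kept, and $x'_t=Y_{I_t}$ if it is not. For $i_0$-blocks and empty intervals, let $x'_t$ be empty. Let $x'=x'_1\cdots x'_N$, and let $y'$ be $y$ truncated or extended to length $z_N$.

\begin{lemma}\label{lm:hyb}
We have $\sum_t\ed(x'_t,X_{I_t})=\Oh(N\gamma)$.
\end{lemma}
\begin{proof}
An $i_0$-block, or a block that fails (a), contributes at most $\gamma$. Any other block contributes at most $2E^5\gamma$. So it suffices to show that $\Oh(N/E^5)$ blocks fail (b) or (c). A block that fails (b) is the first or the last one, or it contains an exposed mismatch. Below a maximal short node of height $d$, the estimated lengths sum to at most $\Lambda+K+\Oh(N\gamma)\le2\Lambda$. Hence at most $2b^d/E^5$ of its $b^d$ leaves fail (c).
\end{proof}

We apply Theorem~\ref{th:est} to $x'$ and $y'$, with $f=L\gamma$ and $\eps=12\eps'$. The lengths $\ell_t$ come from $(*)$. Say that an entry $[p,p')$ is \emph{in range} for $t$ if $|p-z_{t-1}|\le\Lambda$ and $|p'-z_t|\le\Lambda$. By Lemma~\ref{lm:hyb}, $\ed(x',y')\le2K$, and $|x'_1\cdots x'_t|$ is within $2K$ of $z_t$. So $e_t^*$ is in range. For entries out of range, let $c_t$ and $o_t$ be a trivial upper bound.

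Let $e$ be in range. If $I_t$ is not kept, then $g_t(e)$ is known up to $\Oh(\gamma)=o(f)$, either trivially or by $(*)$. This defines both $c_t(e)$ and $o_t(e)$. If $I_t$ is kept, we replace $X_{I_t}$ by $Y_{I_t}$ and use $(*)$ to obtain $g_t(e)\le c_t(e)\le g_t(e)+\Oh(E^5\gamma)$. It remains to find the precise values of the kept blocks.

\subsection{Precise values}

\begin{lemma}\label{lm:oracle}
For a kept block $I_t$ and an entry $e$ in range, there is a value $o_t(e)$ with $g_t(e)\le o_t(e)\le(1+12\eps')g_t(e)$ that does not depend on the coins of Section~\ref{sec:est}. The decoder can compute it if all labels of $I_t\cup\lab(e)$ are $(b^{d(t)/2}/N)$-active.
\end{lemma}
\begin{proof}
Let $I=I_t$ be an $i$-block, and let $I'=\lab(e)\subseteq I_t^+$. The word $Y_{I'}$ is within $\Oh(\gamma)$ edits of $y'[e]$. As $\gamma=o(f)$, it suffices to find $d^*=\ed(X_I,Y_{I'})$ up to error $5\eps'd^*+\Oh(\gamma)$, and then to scale the answer up and add $f$.

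If $c_t(e)>E^6\gamma$, the crude value is precise enough. If $I'$ contains no marked mismatch, then $\ed(X_{I'},Y_{I'})\le\gamma$, and $(*)$ gives $\ed(X_I,X_{I'})$. So assume that $d^*\le2E^6\gamma$ and that both $I$ and $I'$ contain marked mismatches. We choose one $j$-block of $X$ and one of $Y$, and write $G=G_j$.
\begin{itemize}
\item If $2^i<E^{17}\gamma$, let $j=i_0$. Take the blocks that start at the left endpoints of $I$ and $I'$.
\item If $E^{17}\gamma\le2^i<E^{10}\Lambda$, let $2^j=2^i/E^{10}$. Take the block of $X$ that starts at the left endpoint of $I$, and the block of $Y$ that starts at the first $j$-mark in $I'$.
\item If $2^i\ge E^{10}\Lambda$, let $j=i$. Take $I$, which is a block of both words.
\end{itemize}
In the last two cases $G\ge E^7\gamma$, and (a) and (b) give $|X_I|\ge2^i/E^9\ge EG$. In particular, the mark in the second case exists, and it is within $LG$ letters of the start of $I'$.

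The left endpoints of the chosen blocks lie in $I\cup I'$. We also have $b^{d(t)}\le E^6\Lambda/G$. This is immediate if $j=i_0$ or $d(t)=0$, and otherwise it follows from (c). So the left endpoints are $\pi_j$-active. The neighbourhoods of the two blocks contain $I$ and $I'$, respectively. Hence the decoder has recovered the small sketches of all their windows. By Observation~\ref{obs:scales}, it knows the distance of every pair of windows, capped at $\Gamma$, up to relative error $5\eps'$ and additive error $\gamma$.

In the first case, $X_I$ and $Y_{I'}$ are shorter than $\Gamma$. Up to $\gamma$ letters they are windows with $s=\lambda_1=0$, and we are done.

In the other cases, consider the pairs of windows that are obtained, up to $\Oh(\gamma)$ letters, by removing margins of at most $3G$ letters from both ends of $X_I$ and of $Y_{I'}$. By (b), a margin of $X_I$ is within $\Oh(\gamma)$ edits of the equally long margin of $Y_I$. So $(*)$ gives the distance between the left margins and the distance between the right margins. The decoder adds these to the distance between the windows, and minimises the sum over all such pairs. Edit distance is subadditive under concatenation and $d^*\le\Gamma$. Therefore each sum is at least $(1-5\eps')d^*-\Oh(\gamma)$.

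For the upper bound, take the first window of $Y$ that starts inside $Y_{I'}$ with $s$ a multiple of $\mu_j$. Let its length $\lambda_1$ be the multiple of $G$ that leaves a right margin in $[G,2G)$. This $\lambda_1$ is allowed for both blocks. An optimal alignment of $X_I$ and $Y_{I'}$ maps the window to a subword of $X_I$. That subword starts at most $\mu_j+d^*$ letters into $X_I$, and its length is within $d^*$ of $\lambda_1$. Up to $\Oh(\gamma)$ letters it is therefore a window of $X$, with $s$ a multiple of $\gamma$. All four margins are shorter than $3G$, and the sum for this pair is at most $(1+5\eps')d^*+\Oh(\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rec}]
The instance that we have described does not depend on the coins that define the active labels. Hence, with probability $1-o(1)$, Theorem~\ref{th:est} gives a $(1+240\eps')$-approximation of $\ed(x',y')+Nf$. By Lemma~\ref{lm:hyb}, this quantity is $\ed(x,y)\pm\Oh(NL\gamma)=\ed(x,y)\pm o(k)$. The decoder caps the result at $k$. This proves the two-sided case.

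In the one-sided case, the only window of a block is the block itself. Its small sketch is a record if the left endpoint is $(1/N)$-active. A block then has $n^{o(1)}/N$ window records in expectation, so Lemma~\ref{lm:sens} holds with $\kappa=(N^5+S)\,n^{o(1)}/k$. The decoder computes the sketch of $y$ itself and proceeds as before, except that all nodes are long and $I_v^+=I_v$. For a kept block with active labels it has the small sketch of $X_{I_t}$. It obtains $o_t(e)$ by comparing this sketch with the explicit word $Y_{\lab(e)}$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}
The recursion ends with an exact sketch.

\begin{theorem}[{\cite[Theorem 1.1]{KS}}]\label{th:KS}
For $k<n$ there is a two-sided sketch of size $k\cdot2^{\Oh(\sqrt{\log n\log\log n})}$ whose decoder, with probability at least $1-1/n$, returns $\ed(x,y)$ if it is at most $k$, and reports that it is larger otherwise.
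\end{theorem}

Fix $\eta\in(0,1/4]$. We claim that for every constant $\eps>0$ and every power of two $k\le2n$, there is a two-sided $(k,\eps)$-sketch of cost $\sqrt k\,n^{5\eta+o(1)}$ and a one-sided $(k,\eps)$-sketch of cost $n^{5\eta+o(1)}$.

\begin{enumerate}
\item \textbf{Small distances.} For $k<n^{2\eta}$, use a constant number of copies of the sketch of Theorem~\ref{th:KS}. Even if an edit changes all their bits, the cost is at most $k^2n^{o(1)}\le n^{4\eta+o(1)}$.

\item \textbf{Large distances.} For $k\ge n^{2\eta}$, apply Theorem~\ref{th:rec} with $\eps'\le\eps/300$. It needs sketches only for $k'\le\Gamma=E^{17}k/N\le k/n^{\eta/2}$. By induction, the two-sided cost is
\[\big(N^5+\sqrt{N\Gamma}\,n^{5\eta+o(1)}\big)n^{o(1)}\le\sqrt k\,n^{5\eta+o(1)},\]
and the one-sided cost is $(N^5+n^{5\eta+o(1)})\,n^{o(1)}=n^{5\eta+o(1)}$.
\end{enumerate}
The recursion has depth $\Oh(1/\eta)$. So the accuracy parameters stay constant, and the factors $n^{o(1)}$ multiply to $n^{o(1)}$. This proves the claim.

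Given $k\le n$, store the sketches with accuracy $\min(\eps,1)/10$ for all powers of two up to the first one that is at least $k$. In the one-sided case take $k=n$. Apply Observation~\ref{obs:scales} with $k_0=1$, replace an answer below $1/2$ by $0$, and cap the answer at $k$. This is a $(1\pm\eps)$-approximation of $\min(\ed(x,y),k)$. A median of constantly many repetitions makes it correct w.h.p. The bounds hold for every fixed $\eta$ and all large $n$. Letting $\eta$ tend to zero slowly enough gives the sizes $\sqrt k\cdot n^{o(1)}$ and $n^{o(1)}$. \qed

\section{Conclusion}
A relative error of $\eps$ shortens edit distance sketches from about $k$ to about $\sqrt k$ bits, and to $n^{o(1)}$ bits when one word is known. We leave three matters unsettled. The first is whether edit distance pattern matching can be $(1\pm\eps)$-approximated in one pass and $n^{1/2+o(1)}$ space, as the $L_p$ distances can~\cite{SSU}. One obstacle is that our padding inspects all shifts of a window before it selects one. The second is efficiency: the $o(1)$ terms vanish very slowly, and we have not tried to make encoding or decoding fast. Finally, this paper proves no lower bound, and so does not show that the exponent $1/2$ is the best possible.

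\begin{thebibliography}{99}
\small
\bibitem{AIK} A. Andoni, P. Indyk, R. Krauthgamer. Earth mover distance over high-dimensional spaces. SODA 2008.
\bibitem{AKO} A. Andoni, R. Krauthgamer, K. Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. FOCS 2010.
\bibitem{AN} A. Andoni, N. S. Nosatzki. Edit distance in near-linear time: it's a constant factor. FOCS 2020.
\bibitem{Batu} T. Batu, F. Erg\"un, J. Kilian, A. Magen, S. Raskhodnikova, R. Rubinfeld, R. Sami. A sublinear algorithm for weakly approximating edit distance. STOC 2003.
\bibitem{BZ} D. Belazzougui, Q. Zhang. Edit distance: sketching, streaming and document exchange. FOCS 2016.
\bibitem{BK} S. Bhattacharya, M. Kouck\'y. Locally consistent decomposition of strings with applications to edit distance sketching. STOC 2023.
\bibitem{CGK} D. Chakraborty, E. Goldenberg, M. Kouck\'y. Streaming algorithms for embedding and computing edit distance in the low distance regime. STOC 2016.
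\bibitem{CGKKP} T. M. Chan, S. Golan, T. Kociumaka, T. Kopelowitz, E. Porat. Approximating text-to-pattern Hamming distances. STOC 2020.
\bibitem{Cha} M. Charikar. Similarity estimation techniques from rounding algorithms. STOC 2002.
\bibitem{CS} R. Clifford, T. Starikovskaya. Approximate Hamming distance in a stream. ICALP 2016.
\bibitem{FS} Y. Freund, R. E. Schapire. A decision-theoretic generalization of on-line learning and an application to boosting. J. Comput. Syst. Sci., 1997.
\bibitem{JNW} C. Jin, J. Nelson, K. Wu. An improved sketching algorithm for edit distance. STACS 2021.
\bibitem{KPS} T. Kociumaka, E. Porat, T. Starikovskaya. Small space and streaming pattern matching with $k$ edits. FOCS 2021.
\bibitem{KS} M. Kouck\'y, M. Saks. Almost linear size edit distance sketch. STOC 2024; arXiv:2406.11225.
\bibitem{KOR} E. Kushilevitz, R. Ostrovsky, Y. Rabani. Efficient search for approximate nearest neighbor in high dimensional spaces. SIAM J. Comput., 2000.
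\bibitem{MR} X. Mao, A. Rubinstein. Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time. arXiv:2603.29702, 2026.
\bibitem{OAI1} OpenAI. An almost-linear approximation scheme for edit distance. Preprint, github.com/openai/math, 2026.
\bibitem{OAI2} OpenAI. Edit distance in $\ell_1$: matching bounds up to constants in the exponent. Preprint, github.com/openai/math, 2026.
\bibitem{Orl} A. Orlitsky. Interactive communication: balanced distributions, correlated files, and average-case complexity. FOCS 1991.
\bibitem{OR} R. Ostrovsky, Y. Rabani. Low distortion embeddings for edit distance. J. ACM, 2007.
\bibitem{SS} M. Sipser, D. A. Spielman. Expander codes. IEEE Trans. Inf. Theory, 1996.
\bibitem{SSU} T. Starikovskaya, M. Svagerka, P. Uzna\'nski. $L_p$ pattern matching in a stream. arXiv:1907.04405, 2019.
\bibitem{Uzn} P. Uzna\'nski. Small-space streaming Hamming approximation. arXiv:2611.24768, 2026.
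\end{thebibliography}
\end{document}
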